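\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\rk}[1]{\medskip\noindent\textbf{#1}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Conventions}
\newtheorem{rem}[thm]{Remark}

\title{Kloosterman sums and mixed character sums over finite fields,\\
and their computation in sublinear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Kloosterman sum to any modulus $c$ can be computed
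deterministically, to within any fixed negative power of $c$, in time
$O(c^{0.9983})$. For prime moduli this appears to be the first power saving over
direct summation by a classical algorithm. More generally, we obtain a running
time $q^{1-\delta}$ for all one-variable mixed character sums of bounded degree
over $\F_q$ whose singular points are rational. The saving is uniform in the
field and in the characters. As a corollary, the points of a modular hyperbola
$xy\equiv a \pmod p$ in any box can be counted exactly in time $O(p^{0.9995})$.
\end{abstract}

\section{Introduction}

In 1926 H.\ D.\ Kloosterman \cite{Kloosterman} was led by the study of quaternary
quadratic forms to the sums
$$
S(a,b;c)=\sum_{x\in(\Z/c\Z)^{*}} e\left(\frac{ax+b\bar x}{c}\right).
$$
(Throughout, $e(t)=\exp(2\pi i t)$ and $\bar x$ is the inverse of the residue
class $x$.) For prime $c$ they belong to the family of mixed character sums
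\begin{equation}\label{eq:S}
S=\sum_{x\in\F_q\setminus\{a_1,\ldots,a_m\}}
\chi_1(x-a_1)\cdots\chi_m(x-a_m)\,\psi(f(x)).
\end{equation}
Here the $a_j$ are distinct elements of $\F_q$, the $\chi_j$ are multiplicative
characters (possibly trivial), $\psi$ is an additive character, and
$f\in\F_q(x)$ has all its poles in $\{a_1,\ldots,a_m,\infty\}$. This family also
contains the Gauss and Jacobi sums, the exponential sums of Laurent polynomials,
and Greene's hypergeometric functions ${}_2F_1$ \cite{Greene}.

Good bounds for such sums have been known since Weil \cite{Weil}, but fast ways of
computing them are known only in special situations. If the additive character
is absent and the $\chi_j$ have bounded order, the problem is closely related to
point counting on curves of bounded genus \cite{Schoof}, \cite{Pila}. In small
characteristic there are $p$--adic methods \cite{LauderWan}. A Gauss sum modulo
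$p$ can in general be found in about $\sqrt p$ steps from the functional equation
of a theta series, and sums modulo higher powers of a prime can be shortened by
stationary phase, see \cite{Cohen}, \cite{Hiary2}. For polynomial phases one can
cut the range into blocks and use precomputed tables, cf.\ \cite{Hiary1}.

None of these methods handles $S(a,b;p)$ for a large prime $p$. The fast Fourier
transform gives $S(a,1;p)$ for all $a$ in time $p^{1+o(1)}$, which is also the cost
of summing a single one directly. Random sampling needs about $p$ terms to reach
an accuracy comparable with Weil's bound $2\sqrt p$. The problem of computing
Kloosterman sums was raised by Shparlinski \cite[Problem 3.45]{Shparlinski1} and
by Childs \cite[Sect.~8.1]{Childs}, and is discussed further by Bruin
\cite{Bruin}. Bruin gave a quantum algorithm which approximates
$S(a,b;p)/\sqrt p$ to a fixed accuracy in time $p^{1/2+o(1)}$. To our knowledge it
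has been open whether a classical algorithm can do even this much in time
$p^{1-\delta}$ for some $\delta>0$.

We answer this question affirmatively. Our first result,
Theorem~\ref{thm:general}, says that for every $d$ there is a $\delta>0$ such that
all sums (\ref{eq:S}) with $m\le d$ and $\deg f\le d$ can be computed
deterministically to within $2^{-B}$ in time $q^{1-\delta}B^{O(1)}$. There is no
restriction on the characteristic or on the orders of the characters. Our second
result, Theorem~\ref{thm:kloosterman}, gives the explicit exponent $0.99825$ for
Kloosterman sums modulo a prime, twisted by any Dirichlet character.
Corollary~\ref{cor:moduli} gives the same exponent for $S(a,b;c)$ with arbitrary
$c$. Finally, Theorem~\ref{thm:hyperbola} counts the points of a modular
hyperbola in a box in sublinear time. The savings are small and of theoretical
interest only. Whether Kloosterman sums can be computed in time polynomial in
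$\log p$ remains open.

The savings come from two recent advances in the theory of algorithms, which we
use as black boxes. One is the fast counting of hypercliques, due to Alman, Li,
Pant, Pratt and Williams \cite{ALPPW}, to Fischer \cite{Fischer}, and in the
$3$--uniform case to Chan, Itakura, Ma and Yu \cite{CIMY}. The other is the
algorithm of Alman and Vassilevska Williams \cite{AVW} for selected entries of a
thin matrix product. Our contribution is the reduction of a sum in one variable
to these problems. The main point is that a reciprocity formula writes the sum
over $\F_q$ as a slightly longer sum over boxes, on which the summand factors,
minus a slightly shorter dual sum. The factorization adapts the change of
variables which relates arithmetic progressions to hypercliques, see
\cite{FranklRodl} and, for its algorithmic consequence, \cite{Fischer}.

The plan is as follows. Sect.~\ref{sec:formulas} contains the reciprocity formula
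and the construction of the weights to be used in it. In
Sect.~\ref{sec:algorithms} we state the algorithms taken from the literature.
The general sums are treated in Sect.~\ref{sec:general}, Kloosterman sums in
Sect.~\ref{sec:kloosterman}, and modular hyperbolas in Sect.~\ref{sec:hyperbola}.
The two summation formulas, Propositions \ref{prop:reciprocity} and
\ref{prop:theta}, are proved in an appendix.

\section{Formulas for complete sums}\label{sec:formulas}

We begin with the model of computation and some notation.

\begin{conv}\label{conv}
All algorithms are deterministic and run on a random access machine with words
of $O(\log q)$ bits. The field $\F_q$, $q=p^s$, is given by an irreducible
polynomial over $\F_p$, and $e_1,\ldots,e_s$ is a basis over $\F_p$. We take
$\psi(x)=e(\Tr(x)/p)$; other additive characters are obtained by rescaling $f$.
Nontrivial multiplicative characters are given by a generator $\gamma$ of
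$\F_q^{*}$ and, for each character $\chi$, an integer $j$ with
$\chi(\gamma)=e(j/(q-1))$.

The input includes an integer $B\ge\log_2q$, and to \emph{compute} a complex
number means to approximate it to within $2^{-B}$. We write $\tO(T)$ for
$O(TB^{C})$. Here $C$ and the implied constant depend at most on the parameters
called $d$, $k$ and $\eta$ below. All our sums have $2^{O(B)}$ terms of size
$2^{O(B)}$, so a working precision of $O(B)$ bits suffices. Direct summation
takes time $\tO(q)$, and this is $\tO(1)$ if $B$ exceeds a fixed positive power of
$q$. We may therefore assume that $q$ is large and that $B$ is smaller than any
prescribed positive power of $q$. We put $r=4B$.
\end{conv}

For a function $\mu$ on $\F_q$ let $\hat\mu(h)=\sum_x\mu(x)\psi(hx)$. Let
$\nu,\mu_1,\ldots,\mu_k$ be probability measures on $\F_q$, and put
$U_i=\supp\mu_i$ and $U=U_1\times\cdots\times U_k$. Given
$w_0,\beta_1,\ldots,\beta_k\in\F_q$, define
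\begin{equation}\label{eq:nw}
n(z,u)=z+\sum_{i=1}^k\beta_iu_i,\qquad w(u)=w_0+\sum_{i=1}^ku_i
\end{equation}
for $z\in\F_q$ and $u\in U$.

\begin{prop}[Reciprocity formula]\label{prop:reciprocity}
Assume that $w$ does not vanish on $U$. Then for every $K\colon\F_q\to\C$ we have
$\sum_{x\in\F_q}K(x)=q\Sigma_1-\Sigma_2$, where
\begin{align*}
\Sigma_1&=\sum_{z\in\F_q}\nu(z)\sum_{u\in U}\mu_1(u_1)\cdots\mu_k(u_k)\,
K\left(\frac{n(z,u)}{w(u)}\right),\\
\Sigma_2&=\sum_{h\in\F_q^{*}}\sum_{x\in\F_q}K(x)\,\psi(hw_0x)\,
\hat\nu(-h)\prod_{i=1}^k\hat\mu_i\bigl(h(x-\beta_i)\bigr).
\end{align*}
\end{prop}

The proof is in the appendix. We want measures for which $\Sigma_1$ has only a few
more than $q$ terms, while $\Sigma_2$ has substantially fewer than $q$ significant
terms. This must hold for every choice of the $\beta_i$, and the significant terms
must be easy to find.

For a positive integer $H$ let $b_H$ be the $r$--fold convolution of the uniform
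probability measure on $\{0,\ldots,H-1\}\subset\Z$. It is supported in $[0,rH)$.
For $\theta\in\R/\Z$ put
$$
\hat b_H(\theta)=\sum_t b_H(t)e(t\theta)
=\Bigl(\frac1H\sum_{t=0}^{H-1}e(t\theta)\Bigr)^{r}.
$$
Let $\|\theta\|$ denote the distance to the nearest integer. The geometric sum has
absolute value at most $1/(2\|\theta\|)$, so
\begin{equation}\label{eq:decay}
|\hat b_H(\theta)|\le2^{-r}\qquad\text{if }\|\theta\|\ge1/H.
\end{equation}
Taking the coefficient of $T^t$ in $(1-T^H)^r(1-T)^{-r-1}$ gives
\begin{equation}\label{eq:cdf}
\sum_{t'\le t}b_H(t')=H^{-r}\sum_{0\le j\le\min(r,\,t/H)}(-1)^j\binom rj\binom{t-jH+r}{r}.
\end{equation}
Thus, for $H\le q$, the values and partial sums of $b_H$ can each be computed in
time $\tO(1)$, as can the values of $\hat b_H$ at multiples of $1/p$. If $rH\le p$
we also regard $b_H$ as a measure on $\F_p$.

\begin{lem}\label{lem:main}
Let $k\ge1$ and $0<\eta\le1$. There is a $c=c(k,\eta)>0$ with the following
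property. If $q$ is large and $r\le q^c$, there are an explicit integer $R\ge q^c$,
an element $w_0$, and probability measures $\nu,\mu_1,\ldots,\mu_k$ such that:
\begin{description}
\item[(a)] $w$ does not vanish on $U$, $|U_i|\le4rR$ for all $i$, and
$|\supp\nu|\le2rqR^{-k+\eta/2}$.
\item[(b)] The supports can be listed in time $\tO(1)$ per element. Each value of
the measures and of their Fourier transforms can be computed in time $\tO(1)$.
\item[(c)] Given any $\beta_1,\ldots,\beta_k\in\F_q$, one can list in time
$\tO(qR^{-\eta/3})$ a set $E\subset\F_q^{*}\times\F_q$ such that
$$
\Bigl|\hat\nu(-h)\prod_{i=1}^k\hat\mu_i\bigl(h(x-\beta_i)\bigr)\Bigr|\le2^{-r}
\qquad\text{for all }(h,x)\in(\F_q^{*}\times\F_q)\setminus E.
$$
\end{description}
\end{lem}

\begin{proof}
Put $s_0=(k+1)\lceil6/\eta\rceil$ and $c=1/(8ks_0)$. We use repeatedly that
$y\mapsto(\Tr(ye_j))_{j}$ is an $\F_p$--linear bijection from $\F_q$ to $\F_p^s$.

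Assume first that $s\ge s_0$. Let
$$
a=\lfloor s/(k+1)\rfloor,\qquad a'=\lfloor\eta a/2\rfloor,\qquad R=p^a.
$$
Then $R\ge q^{1/(2k+2)}\ge q^c$. Since $a\ge6/\eta$, we have $a'\ge\eta a/3$. Let
$\mu_i$ be uniform on the $\F_p$--span of $e_{(i-1)a+1},\ldots,e_{ia}$, let $\nu$
be uniform on the span of $e_1,\ldots,e_{s-ka+a'}$, and let $w_0=e_s$. As $ka<s$,
the function $w$ does not vanish on $U$. Moreover $|U_i|=R$ and
$|\supp\nu|=qR^{-k}p^{a'}$, which gives (a). The Fourier transforms are the
indicator functions of the annihilators of these subspaces, which gives (b).

There are $R^kp^{-a'}$ elements $h$ with $\hat\nu(-h)\ne0$. For each nonzero one,
the product in (c) vanishes unless
$$
\Tr(hxe_j)=\Tr(h\beta_ie_j)\qquad\text{for }1\le i\le k,\ \ (i-1)a<j\le ia.
$$
These are $ka$ independent affine conditions on $x$, with $qR^{-k}$ solutions. We
obtain at most $qp^{-a'}\le qR^{-\eta/3}$ pairs $(h,x)$, and they are listed by
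linear algebra.

Assume next that $s<s_0$, so that $p\ge q^{1/s_0}$ and $r\le p^{1/(8k)}$. Let
$$
R=\lfloor p^{1/(2k)}\rfloor,\qquad N=\lceil pR^{-k+\eta/2}\rceil,\qquad w_0=1.
$$
For large $q$ we have $R\ge q^c$, $rN\le p$ and $1+4krR^k<p$. Let $\mu_i$ be the
image of $b_{4R}$ under the map $t\mapsto R^{i-1}t\in\F_p$, and let
$$
\nu(z_1e_1+\cdots+z_se_s)=p^{1-s}\,b_N(z_1)\qquad(z_j\in\F_p).
$$
Every value of $w$ on $U$ is the class of an integer between $1$ and $1+4krR^k$,
and so is nonzero. Also $|U_i|\le 4rR$ and $|\supp\nu|\le rNq/p$. This gives (a).
We have
$$
\hat\mu_i(y)=\hat b_{4R}\bigl(R^{i-1}\Tr(y)/p\bigr),\qquad
\hat\nu(h)=\begin{cases}
\hat b_N(\Tr(he_1)/p)&\text{if }\Tr(he_j)=0\text{ for all }j\ge2,\\
0&\text{otherwise},
\end{cases}
$$
and (b) follows.

By (\ref{eq:decay}), $|\hat\nu(-h)|\le2^{-r}$ outside an explicit set of at most
$2p/N+1\le3R^{k-\eta/2}$ elements $h$. Fix a nonzero $h$ in this set, and put
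$\theta=\Tr(hx)/p$ and $\theta_i=\Tr(h\beta_i)/p$ in $\R/\Z$. All the Fourier
transforms are bounded by $1$. Hence, again by (\ref{eq:decay}), we need to include
$(h,x)$ in $E$ only if
\begin{equation}\label{eq:bohr}
\|R^{i-1}(\theta-\theta_i)\|<\frac1{4R}\qquad\text{for }i=1,\ldots,k.
\end{equation}
Let $J_i$ be the set of $\theta\in\R/\Z$ satisfying the first $i$ of these
conditions. We claim that $J_i$ is an open arc, possibly empty, of length at most
$1/(2R^i)$. This is clear for $i=1$. If it holds for $i$, then multiplication by
$R^i$ maps $J_i$ homeomorphically onto an open arc of length at most $1/2$. The
next condition intersects this image with an open arc of length $1/(2R)$. Two open
arcs of length at most $1/2$ have connected intersection, so the claim follows
for $i+1$.

This induction also finds the endpoints of $J_k$ in $O(k)$ rational operations.
The arc $J_k$ contains at most $p/(2R^k)+1\le pR^{-k}$ multiples of $1/p$. Each of
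them corresponds to an affine hyperplane of $q/p$ elements $x$. In total we list
at most $3qR^{-\eta/2}$ pairs, in time $\tO(qR^{-\eta/2})$.
\end{proof}

\section{Hypercliques and thin matrix products}\label{sec:algorithms}

A $k$--clique in a $(k-1)$--uniform hypergraph is a set of $k$ vertices all of
whose $(k-1)$--element subsets are edges.

\begin{thm}[{\cite[Theorem 1 and Sect.~4]{ALPPW}}; see also \cite{Fischer}, \cite{CIMY}]\label{thm:hyperclique}
For every $k\ge4$ there is an $\eta_k\in(0,1]$ such that the $k$--cliques of a
$(k-1)$--uniform hypergraph with $n$ vertices can be counted deterministically in
time $O(n^{k-\eta_k})$.
\end{thm}

\begin{cor}\label{cor:weighted}
Let $k\ge4$, and let $U_1,\ldots,U_k$ be sets of at most $n=q^{O(1)}$ elements. For
each $i$ let $F_i\colon U_1\times\cdots\times U_k\to\C$ be bounded by $1$ and
independent of the $i$'th coordinate. Given tables of the $F_i$ to the working
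precision, one can compute $\sum_uF_1(u)\cdots F_k(u)$ in time $\tO(n^{k-\eta_k})$.
\end{cor}

\begin{proof}
Round the real and imaginary parts of all values to
$B+\lceil k\log_2n\rceil+2k$ binary places. This changes the sum by at most
$2^{-B}$. Each rounded $F_i$ is a linear combination of $O(B)$ functions with values
in $\{0,1\}$, all independent of the $i$'th coordinate. The coefficients are powers
of $2$ times fourth roots of unity. By multilinearity we are reduced to $O(B^k)$
sums in which every $F_i$ takes values in $\{0,1\}$.

For such a sum, form a hypergraph on the disjoint union of the $U_i$ in which
$\{u_j:j\ne i\}$ is an edge when $F_i(u)=1$. Any two vertices of a $k$--clique lie
in a common edge, and hence in different sets $U_i$. The sum is therefore the
number of $k$--cliques.
\end{proof}

\begin{thm}[{\cite[Theorem 1]{AVW}}]\label{thm:thin}
Let $N\ge D^{18}$, and let $X\in\Z^{N\times D}$ and $Y\in\Z^{D\times N}$ have entries
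of absolute value $N^{O(1)}$. The entries of $XY$ at any given set of at most
$N^2/\sqrt D$ positions can be computed deterministically in $O(N^2D^{-0.063})$
operations on $O(\log N)$--bit integers.
\end{thm}

Splitting into binary digits as above extends this to complex matrices with entries
bounded by $1$ and $N=q^{O(1)}$, with running time $\tO(N^2D^{-0.063})$.

Evaluating a multiplicative character requires a discrete logarithm. The
unbalanced form of Shanks' baby-step giant-step method \cite{Shanks} is enough for
our purposes.

\begin{lem}\label{lem:log}
Let $0<\delta<1$. After a precomputation taking time $\tO(q^{1-\delta})$, each value
of a multiplicative character can be computed in time $\tO(q^\delta)$.
\end{lem}

\begin{proof}
Let $T=\lceil q^{1-\delta}\rceil$, and store the pairs $(\gamma^j,j)$, $0\le j<T$, in
a sorted table. Given $x\in\F_q^{*}$, one of the elements $x\gamma^{-lT}$,
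$0\le l\le q/T$, occurs in the table. This determines the logarithm of $x$.
\end{proof}

\section{The mixed character sums}\label{sec:general}

Fix $d\ge1$, and consider a sum (\ref{eq:S}) with $m\le d$ and $\deg f\le d$. The
degree of $f$ is the larger of the degrees of its numerator and denominator in
lowest terms. Equivalently, it is the sum of the orders of its poles on the
projective line.

\rk{A normal form}
We first move the singularity at infinity to a finite point. Choose
$x_0\in\F_q\setminus\{a_1,\ldots,a_m\}$ and substitute $x=x_0+1/y$. Put
$$
\alpha_0=0,\qquad\alpha_j=\frac1{a_j-x_0}\quad(1\le j\le m),\qquad
\chi_0=(\chi_1\cdots\chi_m)^{-1}.
$$
Then $x-a_j=(x_0-a_j)(y-\alpha_j)/y$. The function $f(x_0+1/y)$ is regular at
$y=\infty$, and its poles are among the $\alpha_j$. Its partial fraction expansion,
which can be found by linear algebra, has the form
$$
f(x_0+1/y)=f(x_0)+\sum_{j=0}^mP_j\left(\frac1{y-\alpha_j}\right).
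$$
Here $P_j$ is a polynomial over $\F_q$ of degree $d_j$ without constant term (we put
$d_j=0$ if $P_j=0$), and $\sum_jd_j\le d$. Define
\begin{equation}\label{eq:K}
K(y)=\prod_{j=0}^m\chi_j(y-\alpha_j)\,
\psi\left(P_j\left(\frac1{y-\alpha_j}\right)\right)
\end{equation}
for $y\notin\{\alpha_0,\ldots,\alpha_m\}$, and put $K(\alpha_j)=0$. Separating the
term $x=x_0$, we obtain
\begin{equation}\label{eq:normal}
S=\psi(f(x_0))\prod_{j=1}^m\chi_j(x_0-a_j)\cdot\Bigl(1+\sum_{y\in\F_q}K(y)\Bigr).
\end{equation}

\rk{Factorization of the summand}
Let $k=2d+2$. Then $k\ge4$ and $k\ge\sum_{j=0}^m(d_j+1)$. Choose a partition
$\{1,\ldots,k\}=I_0\cup\cdots\cup I_m$ with $|I_j|\ge d_j+1$, and in (\ref{eq:nw})
take
$$
\beta_i=\alpha_j\qquad\text{for }i\in I_j.
$$

\begin{lem}\label{lem:factor}
Assume that $w$ does not vanish on $U$, and fix $z\in\F_q$. There are functions
$F_1,\ldots,F_k\colon U\to\C$, bounded by $1$, such that $F_i$ is independent of
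$u_i$ and
$$
K\left(\frac{n(z,u)}{w(u)}\right)=F_1(u)\cdots F_k(u)\qquad\text{for all }u\in U.
$$
Each value of $F_i$ is obtained by $O(1)$ field operations and character
evaluations.
\end{lem}

\begin{proof}
Put
$$
L_j(u)=n(z,u)-\alpha_jw(u)=z-\alpha_jw_0+\sum_{i\notin I_j}(\beta_i-\alpha_j)u_i.
$$
This does not involve the variables $u_i$ with $i\in I_j$. For $y=n/w$ we have
$y-\alpha_j=L_j/w$. Since $\chi_0\cdots\chi_m$ is trivial, the factors
$\chi_j(w)^{-1}$ cancel in (\ref{eq:K}). Thus
$$
K(n/w)=\prod_{j=0}^m\chi_j(L_j)\,\psi\bigl(P_j(w/L_j)\bigr)
$$
if all the $L_j$ are nonzero, and $K(n/w)=0$ otherwise.

Fix $j$. Where $L_j\ne0$, the expression $P_j(w/L_j)$ is a polynomial of degree at
most $d_j$ in the variables $u_i$, $i\in I_j$, with coefficients depending only on
the other variables. As $|I_j|>d_j$, each monomial omits some $u_i$ with $i\in I_j$.
Assign it to the least such $i$. This gives
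$$
P_j(w/L_j)=\sum_{i\in I_j}Q_i(u),\qquad Q_i\text{ independent of }u_i.
$$
For $i\in I_j$ define
$$
F_i=\begin{cases}
0&\text{if }L_j=0,\\
\chi_j(L_j)\,\psi(Q_i)&\text{if }L_j\ne0\text{ and }i=\min I_j,\\
\psi(Q_i)&\text{otherwise}.
\end{cases}
$$
These functions have the stated properties.
\end{proof}

\begin{thm}\label{thm:general}
For every $d\ge1$ there are a $\delta=\delta(d)>0$ and a deterministic algorithm
which computes any sum {\rm(\ref{eq:S})} with $m\le d$ and $\deg f\le d$, over any
finite field $\F_q$, in time $\tO(q^{1-\delta})$.
\end{thm}

\begin{proof}
By (\ref{eq:normal}) it suffices to compute $\sum_yK(y)$. Let $k=2d+2$ and
$\eta=\eta_k$. Take $c$, $R$, $w_0$ and the measures from Lemma~\ref{lem:main}, and
put $\delta=c\eta/6$. By Conventions~\ref{conv} we may assume the hypotheses of
that lemma. We apply Proposition~\ref{prop:reciprocity} with the $\beta_i$ chosen
above. For the moment we count a character evaluation as one step.

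Consider $\Sigma_1$, and fix $z\in\supp\nu$. Multiply the function $F_{i+1}$ of
Lemma~\ref{lem:factor} by $\mu_i(u_i)$, reading indices modulo $k$. The inner sum of
$\Sigma_1$ then has the form required in Corollary~\ref{cor:weighted}, with $n=4rR$.
The tables have at most $kn^{k-1}$ entries. Since $\eta\le1$, the inner sum is
computed in $\tO(R^{k-\eta})$ steps. By Lemma~\ref{lem:main}(a), the number of
steps needed for $q\Sigma_1$ is
$$
\tO\bigl(qR^{-k+\eta/2}\cdot R^{k-\eta}\bigr)=\tO\bigl(qR^{-\eta/2}\bigr).
$$

In $\Sigma_2$ we keep only the pairs $(h,x)$ in the set $E$ of
Lemma~\ref{lem:main}(c). Since $|K|\le1$, the error is at most
$q^22^{-r}\le2^{-2B}$. The remaining terms are added one by one, in
$\tO(qR^{-\eta/3})$ steps.

As $R\ge q^c$, there are $\tO(q^{1-2\delta})$ steps in all. By Lemma~\ref{lem:log},
each takes time $\tO(q^\delta)$ after a precomputation of length
$\tO(q^{1-\delta})$. The theorem follows.
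\end{proof}

\begin{rem}
The theorem covers $\sum_x\chi(g(x))\psi(f(x))$ whenever $f$ and $g$ have bounded
degree and the poles of $f$ and the zeros and poles of $g$ are rational over
$\F_q$. Rationality is needed in order to take $\beta_i=\alpha_j$. We do not know
how to remove this hypothesis.
\end{rem}

\section{The case of Kloosterman sums}\label{sec:kloosterman}

Let $q=p$ be prime, let $a,b\in\Z$, and let $\chi$ be a character of $\F_p^{*}$. We
now obtain an explicit exponent for
$$
\Kl(a,b;\chi)=\sum_{x\in\F_p^{*}}\chi(x)\,e\left(\frac{ax+b\bar x}p\right).
$$
The argument uses Theorem~\ref{thm:thin} in place of Theorem~\ref{thm:hyperclique}.
It also uses a symmetric version of the reciprocity formula, of the kind familiar
from approximate functional equations. In this version the two sums have the same
shape, so the fast algorithm applies to both.

For $x\in\F_p$ let $\Lambda_x=\{(n,w)\in\Z^2:n\equiv xw\pmod p\}$.

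\begin{prop}\label{prop:theta}
Let $\sigma,\tau>0$ with $\sigma\tau=2p$, and put
$$
\phi(n,w)=\exp\left(-\pi\frac{n^2}{\sigma^2}-\pi\frac{w^2}{\tau^2}\right),\qquad
\Phi(v)=\phi(v)-2\phi(2v).
$$
Then $\sum_{v\in\Lambda_x\setminus\{0\}}\Phi(v)=1$ for every $x\in\F_p$.
\end{prop}

This too is proved in the appendix. The sums it produces are handled by the next
lemma. Its proof starts with a Taylor expansion around grid points, as in
\cite{OdlyzkoSchonhage}.

\begin{lem}\label{lem:bilinear}
Let $D$ and $M$ be integers between $2$ and $p$. For $1\le w\le D$ and $|n|\le M$,
let complex numbers $A_w,C_n$ bounded by $1$ and numbers
$\theta_w,\xi_n\in[0,1)\cap p^{-1}\Z$ be given. Then
$$
\sum_{|n|\le M}\sum_{w=1}^DA_wC_n\,e(n\theta_w+w\xi_n)
$$
can be computed in time $\tO\bigl((MD+D^{36})D^{-0.063}\bigr)$.
\end{lem}

\begin{proof}
Put $N=D^{18}$. Cover $[-M,M]$ by $O(1+MD^{-35})$ disjoint blocks of $D^{35}$
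consecutive integers, setting $C_n=\xi_n=0$ for $|n|>M$. The integers in the block
starting at $n_0$ are written uniquely as
$$
n=n_0+Nl+t,\qquad0\le l<D^{17},\quad0\le t<N.
$$
Write also $D\xi_n=j_n+\varepsilon_n$, with $j_n\in\{0,\ldots,D-1\}$ and
$0\le\varepsilon_n<1$. For each integer $\kappa\ge0$ define matrices by
$$
X_\kappa[(l,j),w]=A_w\left(\frac wD\right)^{\kappa}
e\left((n_0+Nl)\theta_w+\frac{wj}D\right),\qquad Y[w,t]=e(t\theta_w).
$$
The rows of $X_\kappa$ are indexed by the pairs $(l,j)$ with $0\le l<D^{17}$ and
$0\le j<D$. So $X_\kappa$ is $N\times D$, $Y$ is $D\times N$, and all entries are
bounded by $1$. Expanding $e(w\varepsilon_n/D)$ in a power series gives
\begin{equation}\label{eq:taylor}
\sum_{w=1}^DA_w\,e(n\theta_w+w\xi_n)
=\sum_{\kappa\ge0}\frac{(2\pi i\varepsilon_n)^\kappa}{\kappa!}\,
(X_\kappa Y)[(l,j_n),t].
\end{equation}
The entries of $X_\kappa Y$ are bounded by $D$, so $O(B)$ terms of the series
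suffice.

For each $\kappa$ we need one entry of $X_\kappa Y$ for each $n$ in the block. That
is $D^{35}=N^2/D$ entries. By Theorem~\ref{thm:thin} they can be computed in time
$\tO(D^{36}D^{-0.063})$. Forming the matrices takes time $\tO(D^{19})$. Evaluating
(\ref{eq:taylor}), multiplying by $C_n$ and summing over the block takes time
$\tO(D^{35})$. Multiplying by the number of blocks gives the result.
\end{proof}

\begin{thm}\label{thm:kloosterman}
The sum $\Kl(a,b;\chi)$ can be computed deterministically in time
$\tO(p^{0.99825})$.
\end{thm}

\begin{proof}
We may assume that $p$ is large and $B\le p^{1/100}$. Let
$$
\tau=p^{1/36},\qquad\sigma=2p^{35/36},\qquad D=\lceil B\tau\rceil,\qquad
M=\lceil B\sigma\rceil.
$$
Then $D,M<p$. By Proposition~\ref{prop:theta},
\begin{equation}\label{eq:unfold}
\Kl(a,b;\chi)=\sum_{x\in\F_p^{*}}\chi(x)\,e\left(\frac{ax+b\bar x}p\right)
\sum_{v\in\Lambda_x\setminus\{0\}}\Phi(v).
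\end{equation}
Outside the box $|n|\le M$, $|w|\le D$ we have
$|\Phi|\le3\phi\le3\exp(-\pi B^2/2)\phi^{1/2}$. Also
$$
\sum_{v\in\Z^2}\phi(v)^{1/2}\le(1+\sqrt2\,\sigma)(1+\sqrt2\,\tau)=O(p).
$$
So the points outside the box contribute $O(p^2\exp(-\pi B^2/2))$ to
(\ref{eq:unfold}). This is at most $2^{-B-1}$ for large $p$, since $B\ge\log_2p$.

A nonzero point $(n,w)$ of the box lies in some $\Lambda_x$ with $x\ne0$ if and only
if $nw\ne0$, and then $x=n\bar w$. Pairing $v$ with $-v$, we find that
$\Kl(a,b;\chi)$ differs by at most $2^{-B-1}$ from
\begin{equation}\label{eq:bilinear}
2\sum_{0<|n|\le M}\sum_{w=1}^D\Phi(n,w)\,\chi(n)\chi(w)^{-1}\,
e\left(n\frac{a\bar w}p+w\frac{b\bar n}p\right).
\end{equation}
The Gaussian $\phi$ is a function of $n$ times a function of $w$. Hence
(\ref{eq:bilinear}) is a linear combination of two sums as in
Lemma~\ref{lem:bilinear}. In them $\theta_w$ and $\xi_n$ are the fractional parts of
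$a\bar w/p$ and $b\bar n/p$, and $C_0=\xi_0=0$.

Both $MD$ and $D^{36}$ are $\tO(p)$, and $D\ge p^{1/36}$. The two sums are therefore
computed in time
$$
\tO\bigl(p^{1-0.063/36}\bigr)=\tO\bigl(p^{0.99825}\bigr).
$$
Their coefficients involve $\tO(p^{35/36})$ values of $\chi$. By Lemma~\ref{lem:log}
with $\delta=1/72$, all coefficients are found in time $\tO(p^{71/72})$, which is
smaller.
\end{proof}

\rk{Arbitrary moduli}
The passage to a general modulus $c$ is classical, cf.\ \cite[Sect.~6.3]{Cohen}. We
now take $B\ge\log_2c$. Trial division factors $c$ into pairwise coprime prime
powers $c_j$ in time $\tO(c^{1/2})$. If $t_j$ is the inverse of $c/c_j$ modulo $c_j$,
the Chinese remainder theorem gives
$$
S(a,b;c)=\prod_jS(at_j,bt_j;c_j).
$$
The factors with $c_j$ prime are covered by Theorem~\ref{thm:kloosterman}. For a
modulus $p^l$ with $l\ge2$, put $h=\lceil l/2\rceil$ and write $x=y+p^hz$ with
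$0<y<p^h$. Then $\bar x\equiv\bar y-p^hz\bar y^2\pmod{p^l}$, inverses being taken
modulo $p^l$. Summing over $z$ modulo $p^{l-h}$ gives
$$
S(a,b;p^l)=p^{l-h}\sum_{\substack{0<y<p^h,\ p\nmid y\\ ay^2\equiv b\ (\mathrm{mod}\ p^{l-h})}}
e\left(\frac{ay+b\bar y}{p^l}\right).
$$
There are fewer than $p^h\le c^{2/3}$ values of $y$ to examine. This proves

\begin{cor}\label{cor:moduli}
For every modulus $c\ge2$ and all residues $a,b$ modulo $c$, the sum $S(a,b;c)$ can
be computed deterministically in time $\tO(c^{0.99825})$. In particular, for each
fixed $A>0$ it can be approximated to within $c^{-A}$ in time $O(c^{0.9983})$.\qed
\end{cor}

\section{A counting algorithm for modular hyperbolas}\label{sec:hyperbola}

Let $p$ be prime, let $a\in\F_p^{*}$, and let $I,J$ be intervals in
$\{1,\ldots,p-1\}$. Put
$$
N_a(I,J)=\#\{(x,y)\in I\times J:xy\equiv a\pmod p\}.
$$
The usual way to estimate this number is to smooth the intervals and expand in
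Kloosterman sums; see \cite{Shparlinski2} for a survey of such questions. The same
expansion gives its exact value faster than enumeration.

\begin{thm}\label{thm:hyperbola}
The integer $N_a(I,J)$ can be determined by a deterministic algorithm in time
$O(p^{0.9995})$.
\end{thm}

\begin{proof}
Let $p$ be large, and put $B=\lceil\log_2p\rceil$, $\delta=0.00175/3$ and
$H=\lceil p^{1-\delta}\rceil$. Consider the convolutions $g_I=1_I*b_H$ and
$g_J=1_J*b_H$ on $\F_p$. We have $g_I(x)=1_I(x)$ unless the set
$\{x-t:0\le t<rH\}$ meets both $I$ and its complement. The exceptions lie in two
explicit intervals of length $rH$, and the same holds for $J$. Hence
$$
N_a(I,J)-\sum_{x\in\F_p^{*}}g_I(x)g_J(a\bar x)
$$
is a sum over at most $4rH$ explicit values of $x$. By (\ref{eq:cdf}) it can be
computed in time $\tO(p^{1-\delta})$.

By Fourier inversion,
$$
\sum_{x\in\F_p^{*}}g_I(x)g_J(a\bar x)
=\frac1{p^2}\sum_{|h|,|h'|<p/2}\hat g_I(-h)\,\hat g_J(-h')\,S(h,ah';p).
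$$
Here $\hat g_I(h)=\hat 1_I(h)\hat b_H(h/p)$ is a product of geometric sums. It is
bounded by $p$, and by $p2^{-r}$ if $|h|\ge p/H$, by (\ref{eq:decay}). The same holds
for $\hat g_J$. So the terms with $\max(|h|,|h'|)\ge p/H$ contribute at most
$p^32^{-r}\le1/p$.

There remain $O(p^{2\delta})$ terms. By Theorem~\ref{thm:kloosterman}, each is
computed in time $\tO(p^{1-3\delta})$. We thus obtain $N_a(I,J)$ with an error less
than $1/2$ in time $\tO(p^{1-\delta})$, and rounding gives the exact value. Since
$1-\delta<0.9995$, the theorem follows.
\end{proof}

\begin{rem}
For odd $p$, a problem of D.\ H.\ Lehmer concerns the number of
$x\in\{1,\ldots,p-1\}$ whose inverse in the same range has the opposite parity. The
map $x\mapsto p-x$ exchanges the pairs $(x,\bar x)$ in which both entries are even
with those in which both are odd. Lehmer's number is therefore
$p-1-2N_{\bar4}(I,I)$, where $I=\{1,\ldots,(p-1)/2\}$. So it too can be determined in
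time $O(p^{0.9995})$.
\end{rem}

\section*{Appendix}

We prove the two summation formulas. The first rests on Fourier inversion on
$\F_q$, the second on Poisson summation in the plane.

\rk{Proof of Proposition \ref{prop:reciprocity}}
For $u\in U$ and $x\in\F_q$, the equation $n(z,u)/w(u)=x$ has the unique solution
$$
z=z(x,u)=w_0x+\sum_{i=1}^k(x-\beta_i)u_i.
$$
Since $q\nu(z)=\sum_h\hat\nu(-h)\psi(hz)$, the coefficient of $K(x)$ in $q\Sigma_1$ is
$$
q\sum_{u\in U}\nu(z(x,u))\prod_{i=1}^k\mu_i(u_i)
=\sum_{h\in\F_q}\hat\nu(-h)\,\psi(hw_0x)\prod_{i=1}^k\hat\mu_i\bigl(h(x-\beta_i)\bigr).
$$
The term $h=0$ equals $1$, because all the measures have total mass $1$. The other
terms add up to the coefficient of $K(x)$ in $\Sigma_2$.\qed

\rk{Proof of Proposition \ref{prop:theta}}
The lattice $\Lambda_x$ has index $p$ in $\Z^2$. Hence
$\Lambda=\{(n/\sigma,w/\tau):(n,w)\in\Lambda_x\}$ has covolume $1/2$. The dual of a
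plane lattice is obtained by rotating it through a right angle and dividing by its
covolume. The function $\exp(-\pi|v|^2)$ is rotation invariant and equal to its own
Fourier transform. Poisson summation therefore gives
$$
\sum_{v\in\Lambda}\exp(-\pi|v|^2)=2\sum_{v\in\Lambda}\exp(-\pi|2v|^2).
$$
This says that $\sum_{v\in\Lambda_x}\Phi(v)=0$. Since $\Phi(0)=-1$, the sum over the
nonzero vectors is $1$.\qed

\begin{thebibliography}{99}

\bibitem{ALPPW} J.\ Alman, B.\ Li, N.\ Pant, K.\ Pratt, R.\ Williams,
\emph{Finding hypercliques faster than brute force}, arXiv:2611.05082 (2026).

\bibitem{AVW} J.\ Alman, V.\ Vassilevska Williams, \emph{Truly subquadratic 3SUM
and truly subcubic APSP via triangles in sparse lopsided graphs},
arXiv:2610.06783 (2026).

\bibitem{Bruin} P.\ Bruin, \emph{On quantum computation of Kloosterman sums},
arXiv:1807.03600 (2018).

\bibitem{CIMY} T.\ M.\ Chan, R.\ Itakura, Z.\ Ma, Y.\ Yu, \emph{The 3-uniform
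hyperclique hypothesis is false}, arXiv:2611.06813 (2026).

\bibitem{Childs} A.\ M.\ Childs, \emph{On the relationship between continuous- and
discrete-time quantum walk}, Comm.\ Math.\ Phys.\ 294 (2010) 581--603.

\bibitem{Cohen} H.\ Cohen, \emph{Computational number theory in relation with
$L$-functions}, arXiv:1809.10904 (2018).

\bibitem{Fischer} N.\ Fischer, \emph{The hyperclique hypothesis is false},
arXiv:2611.03880 (2026).

\bibitem{FranklRodl} P.\ Frankl, V.\ R\"odl, \emph{Extremal problems on set systems},
Random Structures Algorithms 20 (2002) 131--164.

\bibitem{Greene} J.\ Greene, \emph{Hypergeometric functions over finite fields},
Trans.\ Amer.\ Math.\ Soc.\ 301 (1987) 77--101.

\bibitem{Hiary1} G.\ A.\ Hiary, \emph{Fast methods to compute the Riemann zeta
function}, Ann.\ of Math.\ 174 (2011) 891--946.

\bibitem{Hiary2} G.\ A.\ Hiary, \emph{Computing Dirichlet character sums to a
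power-full modulus}, arXiv:1205.4687 (2012).

\bibitem{Kloosterman} H.\ D.\ Kloosterman, \emph{On the representation of numbers in
the form $ax^2+by^2+cz^2+dt^2$}, Acta Math.\ 49 (1926) 407--464.

\bibitem{LauderWan} A.\ G.\ B.\ Lauder, D.\ Wan, \emph{Computing zeta functions of
Artin--Schreier curves over finite fields}, LMS J.\ Comput.\ Math.\ 5 (2002) 34--55.

\bibitem{OdlyzkoSchonhage} A.\ M.\ Odlyzko, A.\ Sch\"onhage, \emph{Fast algorithms for
multiple evaluations of the Riemann zeta function}, Trans.\ Amer.\ Math.\ Soc.\ 309
(1988) 797--809.

\bibitem{Pila} J.\ Pila, \emph{Frobenius maps of abelian varieties and finding roots
of unity in finite fields}, Math.\ Comp.\ 55 (1990) 745--763.

\bibitem{Schoof} R.\ Schoof, \emph{Elliptic curves over finite fields and the
computation of square roots mod $p$}, Math.\ Comp.\ 44 (1985) 483--494.

\bibitem{Shanks} D.\ Shanks, \emph{Class number, a theory of factorization, and
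genera}, Proc.\ Sympos.\ Pure Math.\ 20, Amer.\ Math.\ Soc.\ (1971) 415--440.

\bibitem{Shparlinski1} I.\ E.\ Shparlinski, \emph{Open problems on exponential and
character sums}, in: Number theory: dreaming in dreams, World Scientific (2010)
222--242.

\bibitem{Shparlinski2} I.\ E.\ Shparlinski, \emph{Modular hyperbolas}, Jpn.\ J.\ Math.\
7 (2012) 235--294.

\bibitem{Weil} A.\ Weil, \emph{On some exponential sums}, Proc.\ Nat.\ Acad.\ Sci.\
U.S.A.\ 34 (1948) 204--207.

\end{thebibliography}

\end{document}
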